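\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\title{On the regularity of the moving free boundary in the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonnegative solutions of the porous medium equation in $\RR^N$ with an arbitrary integrable initial datum. Outside the initial support, the free boundary is the graph of an arrival time, whose H\"older continuity goes back to Caffarelli and Friedman. We prove that the arrival time is locally Lipschitz, which is optimal, and that it satisfies a universal gradient bound. We deduce that the pressure grows at least linearly away from the moving free boundary, and that this boundary has locally finite $(N-1)$-dimensional measure at every time. We then show that, in space-time, it is a $C^\infty$ hypersurface outside a relatively closed set of dimension at most $N-\ep$. No nondegeneracy, monotonicity or large time assumption is made. Some examples show the limits of these statements.
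\end{abstract}

\section{Introduction}\label{intro}

This paper is concerned with the Cauchy problem
\begin{equation}\label{pme}
\begin{cases}
u_t=\Delta u^m&\text{in }\RR^N\times(0,\infty)\\
u(\cdot,0)=u_0,
\end{cases}
\end{equation}
where $m>1$ and $u_0\in L^1(\RR^N)$ is nonnegative and not identically zero. The function $u$ models the density of a gas, and its pressure $p=\frac m{m-1}u^{m-1}$ satisfies
\begin{equation}\label{pre}
p_t=(m-1)p\,\Delta p+|\nabla p|^2\qquad\text{in }\{p>0\}.
\end{equation}
The gas spreads with finite speed. A point $x$ outside the support $S$ of $u_0$ is reached at a positive time
$$T(x)=\inf\{t>0\ :\ p(x,t)>0\},$$
and the graph of $T$ over $\RR^N\setminus S$ is the {\it moving free boundary}. The rest of $\partial\{p>0\}$ lies over $S$, is at rest, and can be as irregular as the datum. The question we address is how regular the moving free boundary is when nothing more is assumed on $u_0$.

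For $N=1$ the answer is classical (see \cite{CF79}, \cite{Ang}). For $N\ge2$, Caffarelli and Friedman \cite{CF80} proved in 1980 that $T$ is H\"older continuous. This leaves open the possibility that a front which is already moving slows down to zero speed. Caffarelli, V\'azquez and Wolanski \cite{CVW} obtained Lipschitz regularity for large times, and a positive lower bound for the speed under a nondegeneracy condition on $u_0$. In that setting the free boundary is $C^{1,\alpha}$ by \cite{CW} and $C^\infty$ by \cite{Koch}. For regular nondegenerate data, smoothness is also known for short times \cite{DH}, and for all times under a concavity assumption \cite{DHL}. Kim and Zhang \cite{KZ} proved nondegeneracy, also with a drift, under a local assumption of monotonicity in a cone of directions. Kienzler, Koch and V\'azquez \cite{KKV} proved that flat solutions are smooth, and deduced that every compactly supported solution is smooth after a sufficiently long time.

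These results do not cover a general solution at intermediate times, when fronts collide and holes close, and when $\nabla p$ may be unbounded \cite{AG}. To the best of our knowledge, in that regime it was not known whether the speed has a positive lower bound, whether the free boundary has finite measure, or whether it is smooth almost everywhere. We answer the three questions in the affirmative. The basic result is the estimate
\begin{equation}\label{main}
|\nabla\log T(x)|\le\frac{C(N,m)}{\dist(x,S)}\qquad\text{for a.e. }x\in\RR^N\setminus S.
\end{equation}
It says that the speed $1/|\nabla T|$ of the front is never less than a fixed fraction of its past average speed $\dist(x,S)/T(x)$. In general $T$ is not of class $C^1$.

The idea of the proof comes from the $BV$ estimate of Buttazzo, Casado-D\'{\i}az and Maestre \cite[Theorem 3.6]{BCM} for the equation $-\Delta v+g(v)=f$. They differentiate the equation and multiply by $\nu=\nabla v/|\nabla v|$. This produces the term $|D^2v\,(I-\nu\otimes\nu)|^2/|\nabla v|$ with a favourable sign. The one second derivative missing from this term, $D^2v\,\nu\cdot\nu$, appears on the boundary of the domain, where they eliminate it by means of the equation. We do the same for \eqref{pre}, with a cut-off function in place of the boundary. The favourable term absorbs the other second derivatives created by the cut-off, and the equation turns the remaining one into $p_t$, which is controlled through the Aronson--B\'enilan inequality. The resulting inequality can also be seen as an infinitesimal form of Caffarelli's sup-convolutions with variable radius \cite{Caf}, a version of which is used in \cite{KZ}. We place the cut-off in the region not yet reached by the gas, and this is why no assumption on $u_0$ is needed.

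Section \ref{Not} contains the notation and the classical facts we use. In Section \ref{S1} we prove \eqref{main}, the nondegeneracy of the pressure, and the measure estimate. In Section \ref{S2} we combine these results with the theorem of \cite{KKV} to obtain partial $C^\infty$ regularity. Section \ref{S3} is devoted to examples.

\section{Notation}\label{Not}

\begin{itemize}
\item $B_r(x)$ is the open ball, $B_r=B_r(0)$, $|E|$ is the Lebesgue measure of $E$, and $\HH^k$ is the Hausdorff measure. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $N$ and $m$.
\item We set
$$a=m-1,\qquad\kappa=\frac N{aN+2},\qquad\theta=1-a\kappa=\frac2{aN+2}\in(0,1).$$
\item $S$ is the support of the measure $u_0\,dx$, and
$$U=\RR^N\setminus S,\quad R(x)=\dist(x,S),\quad\Om_t=\{p(\cdot,t)>0\},\quad\Gamma_t=U\cap\partial\Om_t.$$
\item For $\overline B_r(x)\subset U$ we write
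$$\tau(x,r)=T(x)-\inf_{\overline B_r(x)}T.$$
\item By a {\it pressure} we mean the pressure of a solution of \eqref{pme}, possibly translated in time. Its initial time is $0$ unless we say otherwise. This class is preserved by restarting the solution at a later time, and by the rescalings
\begin{equation}\label{scal}
p\ \longmapsto\ \frac\tau{r^2}\,p(x_0+rx,\,t_0+\tau t),\qquad r,\tau>0.
\end{equation}
\end{itemize}

We use the following classical facts, for which the general reference is \cite{Vaz}. The solution of \eqref{pme} conserves its mass and obeys the comparison principle, in $\RR^N$ and in cylinders. It is continuous for $t>0$ and smooth where it is positive. It has compact support at each time if $S$ is compact. Moreover, $p\le Mt^{\theta-1}$ with $M=M(N,m,\|u_0\|_{L^1})$, and the Aronson--B\'enilan inequality \cite{AB} holds:
\begin{equation}\label{AB}
\mu_t:=\Delta p(\cdot,t)+\frac\kappa t\quad\text{is a nonnegative Radon measure for every }t>0.
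\end{equation}
A locally bounded family of solutions is locally equicontinuous \cite{DiB}. Its limits are weak solutions, and by parabolic regularity the convergence is in $C^\infty_{loc}$ where the limit is positive. A continuous nonnegative weak solution in a strip $\RR^N\times[0,t_0)$ is determined by its initial value \cite{DK}.

For $s>0$ and standard mollifiers $\rho_\ep$, the {\it approximations starting at time $s$} are the bounded solutions $p^\ep$ of \eqref{pre} in $\RR^N\times[s,\infty)$ with
\begin{equation}\label{app}
p^\ep(\cdot,s)=p(\cdot,s)*\rho_\ep+\ep.
\end{equation}
They are smooth, with bounded derivatives and $p^\ep\ge\ep$, and they converge to $p$ locally uniformly in $\RR^N\times[s,\infty)$. For every smooth solution of \eqref{pre}, the function $w=\Delta p$ satisfies
\begin{equation}\label{eqw}
w_t-ap\,\Delta w-2m\nabla p\cdot\nabla w=aw^2+2|D^2p|^2\ge w^2/\kappa.
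\end{equation}
Since $\Delta p^\ep(\cdot,s)\ge-\kappa/s$, comparison with $-\kappa/t$ gives $\Delta p^\ep\ge-\kappa/t$. Hence
\begin{equation}\label{ABe}
t\,p^\ep_t+p^\ep\ge t|\nabla p^\ep|^2+\theta p^\ep\qquad\text{for }t\ge s.
\end{equation}

Finally, let $\mu$ be a nonnegative Radon measure, $E$ a Borel set, and $D_k\mu(x)=\limsup_{r\to0}r^{-k}\mu(B_r(x))$. By \cite[Theorem 2.56]{AFP},
\begin{equation}\label{den1}
D_k\mu\ge\lambda\ \text{ on }E\quad\Longrightarrow\quad\mu(E)\ge c_k\lambda\,\HH^k(E).
\end{equation}
In particular,
\begin{equation}\label{den2}
D_k\mu<\infty\quad\HH^k\text{-a.e.},\qquad\quad\mu(E)=0\ \Longrightarrow\ D_k\mu=0\quad\HH^k\text{-a.e. in }E.
\end{equation}

\section{The speed of the free boundary}\label{S1}

We begin with three propagation estimates of a well known type (see \cite{AuBa} for the first one and \cite{CF80}, \cite{Vaz} for the others). We include their short proofs.

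\begin{Pro}\label{Pprop}
Set $C_1=8/\theta$. Every pressure has the following properties.
\begin{itemize}
\item[(i)] For $x,y\in\RR^N$ and $0<s<t$,
\begin{equation}\label{HL}
s^{1-\theta}p(y,s)\le t^{1-\theta}p(x,t)+\frac{\theta|x-y|^2}{4(t^\theta-s^\theta)}.
\end{equation}
\item[(ii)] Let $0\le s<t$. If $p(\cdot,s)=0$ in $B_r(y)$, $p\le M$ in $B_r(y)\times(s,t]$, and $r^2\ge C_1M(t-s)$, then $p(y,t)=0$.
\item[(iii)] If $u_0=0$ in $B_1$ and $p\le Mt^{\theta-1}$ in $B_1\times(0,1/2]$, then $p=0$ in $B_{1/2}\times(0,t_*]$, where $t_*\in(0,1/2]$ depends only on $N$, $m$ and $M$.
\end{itemize}
\end{Pro}

\begin{Rem}\label{Rpos}
By \eqref{HL}, the function $t^{1-\theta}p$ is nondecreasing in $t$, so that $\{p>0\}=\{t>T(x)\}$. Letting $t\to\infty$ in \eqref{HL} shows that $T$ is finite everywhere. By (iii) and scaling, $T>0$ in $U$.
\end{Rem}

The next proposition adapts the computation of \cite{BCM}. It involves the linearization of \eqref{pre},
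$$\LL z=z_t-ap\,\Delta z-2\nabla p\cdot\nabla z-a(\Delta p)z.$$

\begin{Pro}\label{Pkato}
Let $p$ be a smooth positive solution of \eqref{pre}, and let $\varphi=\varphi(x)\ge0$ be smooth. Then $\LL(tp_t+p)=0$. Moreover, in the set $\{\varphi|\nabla p|>0\}$,
\begin{equation}\label{kato}
\LL\big(\varphi|\nabla p|\big)\le ap|\nabla p|\Big((N-1)\frac{|\nabla\varphi|^2}\varphi-\Delta\varphi\Big)-2p_t\,\nabla\varphi\cdot\frac{\nabla p}{|\nabla p|}.
\end{equation}
\end{Pro}

The right-hand side of \eqref{kato} contains no second derivative of $p$. This leads to the central theorem of the paper.

\begin{Thm}\label{Tlip}
There exists $C_0=C_0(N,m)$ such that, for every solution of \eqref{pme},
\begin{equation}\label{harn}
T(y)\ge T(x)\,e^{-C_0|x-y|/R(x)}\qquad\text{if }x\in U,\ |x-y|<R(x)/4.
\end{equation}
In particular, $T$ is locally Lipschitz in $U$ and $|\nabla\log T|\le C_0/R$ a.e. in $U$.
\end{Thm}

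\begin{Rem}\label{Rres}
Since $C_0$ does not depend on the datum, the theorem can be applied to the solution restarted at any time $s$. Thus, if $T\ge s$ in a ball $B$, then $T>s$ in $B$ and
\begin{equation}\label{loc}
|\nabla\log(T-s)|\le\frac{C_0}{\dist(\cdot,\partial B)}\qquad\text{a.e. in }B.
\end{equation}
\end{Rem}

\begin{Thm}\label{Tmeas}
For every $t>0$ we have $\Gamma_t=\{x\in U:T(x)=t\}$, and
\begin{equation}\label{nond}
\sup_{B_r(x)}p(\cdot,t)\ge c\,\frac{R(x)}t\,r\qquad\forall\,x\in\Gamma_t,\ \forall\,r<R(x)/4.
\end{equation}
Moreover, $\HH^{N-1}(\Gamma_t\cap K)<\infty$ for every compact set $K\subset U$. If $S$ is compact, then
\begin{equation}\label{iso}
\int_{\Gamma_t}\dist(x,S)\,d\HH^{N-1}\le C\,|\overline{\Om_t}|.
\end{equation}
\end{Thm}

We turn to the proofs.

\begin{proof}[Proof of Proposition \ref{Pprop}]
For (i), take the approximations starting at time $s$, and set $q=t^{1-\theta}p^\ep$ and $\sigma=t^\theta/\theta$. Then \eqref{ABe} reads $q_\sigma\ge|\nabla q|^2$. Along a line with $dx/d\sigma=v$, the derivative of $q$ is therefore at least $|\nabla q|^2+v\cdot\nabla q\ge-|v|^2/4$. We integrate and let $\ep\to0$.

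For (ii), we compare $p$ in $B_r(y)\times(s,t]$ with the explicit solution
$$(x,t')\longmapsto\frac{\theta|x-y|^2}{4(2t-s-t')}.$$
It is at least $M$ on the lateral boundary, and it vanishes at $x=y$.

For (iii), we may assume $u_0$ bounded. Indeed, the solutions with data $\min\{u_0,k\}$ satisfy the same hypotheses and increase to $u$. Set $t_j=2^{-j}t_*$ and $r_j=(C_1Mt_{j+1}^\theta)^{1/2}$, and choose $t_*$ so that $\sum_{j\ge0}r_j\le1/4$. As $p$ is bounded, (ii) gives $p(\cdot,t_j)=0$ in $B_{3/4}$ for large $j$. Again by (ii), if $p(\cdot,t_{j+1})=0$ in $B_\rho$ with $\rho\le1$, then $p(\cdot,t_j)=0$ in $B_{\rho-r_j}$. Hence $p(\cdot,t_*)=0$ in $B_{1/2}$. The same holds at earlier times by (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pkato}]
Differentiating \eqref{pre} gives $\LL p_t=0$ and $\LL\partial_ip=0$, while $\LL p=-p_t$. This proves $\LL(tp_t+p)=0$.

Set $G=|\nabla p|$ and $\nu=\nabla p/G$. We multiply the equation $\LL\partial_ip=0$ by $\nu_i$ and sum over $i$, obtaining
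$$\LL G=-ap\,\frac{A^2}G,\qquad A^2:=|D^2p|^2-|D^2p\,\nu|^2=|D^2p\,(I-\nu\otimes\nu)|^2.$$
At a given point choose orthonormal coordinates with $\nu=e_1$, so that $A^2=\sum_{i\ge1,\,j\ge2}p_{ij}^2$. Then
$$\nabla G=D^2p\,\nu=(\Delta p)\nu+b,\qquad b=\Big(-\sum_{j\ge2}p_{jj},\,p_{12},\dots,p_{1N}\Big),\qquad|b|\le\sqrt{N-1}\,A.$$
Consequently,
\[\begin{split}
\LL(\varphi G)&=\varphi\LL G-apG\Delta\varphi-2ap\nabla\varphi\cdot\nabla G-2G^2\,\nabla\varphi\cdot\nu\\
&=ap\Big(-\frac{\varphi A^2}G-2\nabla\varphi\cdot b-G\Delta\varphi\Big)-2\big(ap\Delta p+G^2\big)\nabla\varphi\cdot\nu.
\end{split}\]
By \eqref{pre}, $ap\Delta p+G^2=p_t$. By Young's inequality,
$$2|\nabla\varphi||b|\le\frac{\varphi A^2}G+(N-1)\frac{|\nabla\varphi|^2}\varphi\,G.$$
This proves \eqref{kato}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tlip}]
By \eqref{scal} and Remark \ref{Rpos}, we may assume $x=0$, $R(0)=1$ and $T(0)=1$. Then $p(0,1)=0$. From \eqref{HL} and $1-t^\theta\ge\theta(1-t)$ we get
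\begin{equation}\label{sup}
p\le\frac1{4t^{1-\theta}(1-t)}\qquad\text{in }B_1\times(0,1).
\end{equation}
Proposition \ref{Pprop}(iii) provides $t_*=t_*(N,m)$ such that $p=0$ in $B_{1/2}\times(0,t_*]$.

Fix $t^*\in(t_*,1)$ and $\varphi=\zeta^2$, where $\zeta\in C_c^\infty(B_{1/2})$ equals $1$ in $B_{1/4}$. Let $p^\ep$ be the approximations starting at time $t_*$, let $\LL$ be the linearization at $p^\ep$, and set
$$G=|\nabla p^\ep|,\qquad Z=tp^\ep_t+p^\ep.$$
For small $\ep$, \eqref{app} and \eqref{sup} give
$$\varphi G=0\ \text{ at }t=t_*,\qquad p^\ep\le\frac C{1-t}\ \text{ in }B_{1/2}\times[t_*,t^*],$$
with $C$ independent of $t^*$. By \eqref{ABe} we have $Z\ge tG^2+\theta p^\ep>0$, and so
$$t|p^\ep_t|=|Z-p^\ep|\le\frac Z\theta,\qquad p^\ep G\le\frac{\sqrt{p^\ep}}{2\sqrt{\theta t}}\,Z.$$
Since $|\nabla\varphi|^2/\varphi=4|\nabla\zeta|^2$, inequality \eqref{kato} yields a constant $C_2=C_2(N,m)$ such that
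$$\LL(\varphi G)\le\frac{C_2}{\sqrt{1-t}}\,Z\qquad\text{in }\{\varphi G>0,\ t_*\le t\le t^*\}.$$

Define
$$g(t)=C_2\int_{t_*}^t\frac{ds}{\sqrt{1-s}}\le2C_2,\qquad F=\varphi G-gZ.$$
Since $\LL(gZ)=g'Z$, we have $\LL F\le0$ where $\varphi G>0$. Take $\Lambda>a\sup|\Delta p^\ep|$. If $F$ were positive somewhere in $\RR^N\times[t_*,t^*]$, then $e^{-\Lambda t}F$ would attain a positive maximum, at a point where $\varphi G>0$ and $t>t_*$. At that point $F_t\ge\Lambda F$, $\nabla F=0$ and $\Delta F\le0$. Thus $\LL F\ge(\Lambda-a\Delta p^\ep)F>0$, a contradiction. Hence $F\le0$, and with $C_0=2C_2$,
\begin{equation}\label{grad}
|\nabla p^\ep|\le C_0\,(tp^\ep_t+p^\ep)\qquad\text{in }B_{1/4}\times[t_*,t^*].
\end{equation}

Suppose now that $T(y)<s<e^{-C_0|y|}$ for some $y\in B_{1/4}$. Then $p(y,s)>0$, and so $s>t_*$. Choose $t^*=se^{C_0|y|}<1$. By \eqref{grad}, the function $tp^\ep$ is nondecreasing along the curve
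$$\lambda\longmapsto\big((1-\lambda)y,\ se^{C_0\lambda|y|}\big),\qquad0\le\lambda\le1.$$
Letting $\ep\to0$ we get $t^*p(0,t^*)\ge s\,p(y,s)>0$, which contradicts $T(0)=1$. This proves \eqref{harn}. The last assertion follows by exchanging $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmeas}]
By continuity, $T=t$ on $\Gamma_t$. Conversely, let $x\in U$ and $t=T(x)$. Then $p(x,t)=0$. If $p(\cdot,t)$ vanished near $x$, Proposition \ref{Pprop}(ii) would give $T(x)>t$. Hence $x\in\Gamma_t$.

Let $\overline B_r(x)\subset U$. By what we have just seen, $\tau=\tau(x,r)$ is positive. Moreover,
\begin{equation}\label{taup}
\tau\cdot\max_{\overline B_r(x)\times[T(x)-\tau,\,T(x)]}p\ \ge\ \frac{r^2}{4C_1}.
\end{equation}
Indeed, $p(\cdot,t-\tau)=0$ in $B_r(x)$. If \eqref{taup} failed, Proposition \ref{Pprop}(ii), used in balls of radius $r/2$, would give $p(\cdot,t)=0$ in $B_{r/2}(x)$.

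If $r<R(x)/4$, then \eqref{harn} gives $\tau\le C_0rt/R(x)$ and $t-\tau\ge e^{-C_0}t$. By Remark \ref{Rpos}, the maximum in \eqref{taup} is at most $e^{C_0}\sup_{B_r(x)}p(\cdot,t)$. This proves \eqref{nond}.

The function $v=p(\cdot,t)+\frac\kappa{2Nt}|\cdot-x|^2$ is continuous and nonnegative, with $v(x)=0$ and $\Delta v=\mu_t\ge0$. Its supremum on $B_r(x)$ is bounded by a constant times its mean on $\partial B_{2r}(x)$. Jensen's formula for that mean gives
\begin{equation}\label{jen}
\sup_{B_r(x)}p(\cdot,t)\le C\int_0^{2r}\frac{\mu_t(B_\rho(x))}{\rho^{N-1}}\,d\rho.
\end{equation}
Together with \eqref{nond}, this shows that $D_{N-1}\mu_t\ge cR/t$ on $\Gamma_t$. Applying \eqref{den1} on each set $\{2^j\le R<2^{j+1}\}$ we obtain
$$\int_ER\,d\HH^{N-1}\le Ct\,\mu_t(E)\qquad\text{for every Borel set }E\subset\Gamma_t.$$
This proves the local finiteness. If $S$ is compact, the measure $\Delta p(\cdot,t)$ is supported in the compact set $\overline{\Om_t}$ and has integral zero. Hence $t\mu_t(\overline{\Om_t})=\kappa|\overline{\Om_t}|$, and \eqref{iso} follows.
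\end{proof}

\section{Applications to partial regularity}\label{S2}

We now study the set where the moving free boundary is smooth.

\begin{Def}
A point $x\in U$ is regular if $T$ is $C^\infty$ near $x$, $\nabla T(x)\ne0$, and $p$ is $C^\infty$ up to the boundary of $\{p>0\}$ near $(x,T(x))$. The other points of $U$ form the singular set $\Sigma$, which is relatively closed in $U$.

A point $x\in\Gamma_t$ is a collision point if every sequence $r\to0$ has a subsequence along which $r^{-1}p(x+ry,t)$ converges, locally uniformly in $y$, to a function $\alpha(e\cdot y)_++\beta(-e\cdot y)_+$ with $\alpha,\beta>0$ and $|e|=1$.
\end{Def}

\begin{Thm}\label{Tdim}
There exists $\ep_0=\ep_0(N,m)\in(0,1]$ such that, for every solution of \eqref{pme} and every compact set $K\subset U$, the upper Minkowski dimension of $\Sigma\cap K$ is at most $N-\ep_0$. In particular, the moving free boundary is a $C^\infty$ hypersurface of $\RR^{N+1}$ outside a relatively closed set of Hausdorff dimension at most $N-\ep_0$.
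\end{Thm}

\begin{Rem}
Since $T$ is locally Lipschitz, Eilenberg's inequality \cite[Theorem 7.7]{Mat} shows, for $N\ge2$, that $\Sigma\cap\Gamma_t$ has Hausdorff dimension at most $N-1-\ep_0$ for almost every $t$. Our proof gives no explicit value of $\ep_0$. The third example in Section \ref{S3} has a singular set of dimension at least $N-1$, and we do not know whether one can take $\ep_0=1$.
\end{Rem}

The next result holds at every time, including the exceptional ones.

\begin{Thm}\label{Tall}
For every $t>0$, $\HH^{N-1}$-almost every point of $\Gamma_t$ is either regular or a collision point.
\end{Thm}

Smoothness will come from the following theorem of Kienzler, Koch and V\'azquez.

\begin{Thm}[\cite{KKV}]\label{TKKV}
There exists $\delta_0=\delta_0(N,m)>0$ with the following property. Assume that $(0,0)$ is a free boundary point of a solution whose pressure satisfies
$$(x_N+t-\delta_0)_+\le p\le(x_N+t+\delta_0)_+\qquad\text{in }B_1\times(-1,0].$$
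Then, in $B_{1/2}\times(-1/2,0]$, the free boundary is a $C^\infty$ hypersurface and $p$ is $C^\infty$ up to it. Moreover, $|\nabla p-e_N|+|p_t-1|\le1/2$ in the part of this cylinder where $p>0$.
\end{Thm}

Its hypothesis requires $p$ to vanish ahead of the front, which does not follow from uniform closeness to a plane wave. We therefore keep track of the pair $(p,T)$. Fix $\delta=\min\{\delta_0/3,1/20\}$.

\begin{Def}\label{Dflat}
Let $\rho>0$ and $\ell(x,t)=\xi\cdot(x-z)+|\xi|^2(t-s)$ with $\xi\ne0$. A pair of continuous functions $P(x,t)$, $\Theta(x)$ is flat in the cylinder $\mathcal C=\overline B_{2\rho}(z)\times[s-2\rho/|\xi|,\,s+2\rho/|\xi|]$ if, for such an $\ell$,
$$|P-\ell_+|<\delta\rho|\xi|\ \text{ in }\mathcal C,\qquad|\ell(x,\Theta(x))|<\delta\rho|\xi|\ \text{ in }\overline B_{2\rho}(z).$$
\end{Def}

\begin{Rem}\label{Rflat}
Flatness is invariant under \eqref{scal} and stable under small uniform perturbations of the pair. If $(p,T)$ is flat in $\mathcal C$ and $\overline B_{2\rho}(z)\subset U$, then every point of $B_{\rho/8}(z)$ is regular.

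To see this, normalize so that $z=0$, $s=0$, $\xi=e_N$ and $\rho=1$. Where $p>0$ we have $\ell>-\delta$, and therefore $(\ell-\delta)_+\le p\le(\ell+2\delta)_+$ in $\mathcal C$. Take $x_1=-e_N/4$ and $t_1=T(x_1)$, so that $|t_1-1/4|<\delta$. Theorem \ref{TKKV} applies at $(x_1,t_1)$, and the graph of $T$ over $B_{1/8}$ lies in $B_{1/2}(x_1)\times(t_1-1/2,t_1)$.
\end{Rem}

A Lipschitz bound on the arrival times makes the positivity sets stable under limits.

\begin{Pro}\label{Pcomp}
Let $B$ be a ball and $I=(\alpha,\beta)$ a bounded interval. Let $p_k$ be pressures with initial times at most $\alpha-1$ and with $B\subset U_k$. Assume that the $p_k$ are locally uniformly bounded in $B\times I$, that the $T_k$ are locally uniformly Lipschitz in $B$, and that $T_k\to\Theta>\alpha$ in $B$. Then a subsequence of $p_k$ converges locally uniformly to the pressure $P$ of a weak solution in $B\times I$, and
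\begin{equation}\label{posi}
\{P>0\}=\{(x,t)\in B\times I\ :\ t>\Theta(x)\}.
\end{equation}
\end{Pro}

We say that a pressure is {\it normalized} if its initial time is at most $-3$, $\overline B_1\subset U$, and
\begin{equation}\label{norm}
T(0)=0,\qquad\tau(0,1)=1,\qquad\tau(0,1/2)\ge1/16.
\end{equation}

\begin{Pro}\label{Phole}
There exists $\eta=\eta(N,m)\in(0,1)$ such that, for every normalized pressure, $B_1$ contains a ball of radius $\eta$ made of regular points.
\end{Pro}

\begin{proof}[Proof of Proposition \ref{Pcomp}]
The convergence follows from equicontinuity. Clearly $P=0$ for $t<\Theta(x)$, and by continuity also for $t=\Theta(x)$.

Let $\Theta(x)<t<\beta$. There is $L$ such that $\tau_k(x,r)\le Lr$ for all $k$ and all small $r$. By \eqref{taup}, $p_k\ge r/(4C_1L)$ at some point of $\overline B_r(x)\times[T_k(x)-Lr,T_k(x)]$. We apply \eqref{HL} between that point and $(x,t)$, to the solution restarted at time $\alpha-1$. For small $r$ and large $k$ this gives
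$$p_k(x,t)\ge c'r-C'r^2,$$
where $c',C'>0$ do not depend on $r$ or $k$. Fixing $r$ small, we conclude that $P(x,t)>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Phole}]
Set $D=B_1\times(-2,0)$. Normalized pressures are locally uniformly bounded in $D$. This follows from $p(0,0)=0$ and \eqref{HL}, applied to the solution restarted at time $-3$. They satisfy $\Delta p\ge-\kappa$ in $D$ by \eqref{AB}, and \eqref{loc} gives
$$|\nabla\log(1+T)|\le\frac{C_0}{1-|x|}\qquad\text{a.e. in }B_1.$$
Let $\KK$ be the closure of the set of normalized pairs $(p,T)$, for locally uniform convergence in $D$ and in $B_1$. By the Ascoli--Arzel\`a theorem and Proposition \ref{Pcomp}, $\KK$ is compact. Every $(P,\Theta)\in\KK$ satisfies \eqref{posi} and $\Delta P\ge-\kappa$. Moreover, $\Theta$ is locally Lipschitz, $\Theta>-1$, and $\min_{\overline B_{1/2}}\Theta\le-1/16$.

We claim that every $(P,\Theta)\in\KK$ is flat in some cylinder contained in $D$. The claim implies the proposition. Indeed, otherwise there would be normalized pairs $(p_k,T_k)$ with no regular ball of radius $1/k$ in $B_1$, converging to an element of $\KK$. For large $k$ they would all be flat in one fixed cylinder, contradicting Remark \ref{Rflat}.

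To prove the claim, let $(p_k,T_k)$ be normalized pairs converging to $(P,\Theta)$. Since $P$ is locally bounded and $\Delta P\ge-\kappa$, the measure
$$\omega=|\Delta P|\,1_{\{P>0\}}\,dx\,dt$$
is locally finite in $D$. It gives no mass to the graph of $\Theta$ over the nonempty open set $\{\Theta<0\}$, and this graph has positive $\HH^N$ measure. By \eqref{den2} in $\RR^{N+1}$, there is $y\in B_1$ such that
\begin{equation}\label{zero}
\Theta(y)<0,\qquad D_N\omega\big(y,\Theta(y)\big)=0.
\end{equation}

Put $h(r)=\Theta(y)-\min_{\overline B_r(y)}\Theta=\lim_k\tau_k(y,r)$. For small $r$ we have
$$c'r^2\le h(r)\le C'r,$$
with positive constants independent of $r$. The upper bound holds because $\Theta$ is locally Lipschitz. The lower bound follows from \eqref{taup}, because the $p_k$ are uniformly bounded near $(y,\Theta(y))$. By the lower bound, there is a sequence $r_j\to0$ with $h(r_j/2)\ge h(r_j)/8$. With $h_j=h(r_j)$, define
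$$P_j(x,t)=\frac{h_j}{r_j^2}\,P\big(y+r_jx,\,\Theta(y)+h_jt\big),\qquad\Theta_j(x)=\frac{\Theta(y+r_jx)-\Theta(y)}{h_j}.$$
For each large $j$, this pair is the limit as $k\to\infty$ of the rescalings \eqref{scal} of $(p_k,T_k)$ with centre $(y,T_k(y))$ and parameters $r_j$, $\tau_k(y,r_j)$. These rescalings are normalized for large $k$. Hence $(P_j,\Theta_j)\in\KK$, and a subsequence converges to some $(Q,\Xi)\in\KK$.

By a change of variables, $h_j\le C'r_j$ and \eqref{zero},
$$\int_{D\cap\{P_j>0\}}|\Delta P_j|\,dx\,dt=r_j^{-N}\,\omega\Big(B_{r_j}(y)\times\big(\Theta(y)-2h_j,\Theta(y)\big)\Big)\longrightarrow0.$$
Therefore $\Delta Q=0$ in $\{Q>0\}$. In this set, \eqref{eqw} gives $D^2Q=0$ and \eqref{pre} gives $Q_t=|\nabla Q|^2$. It follows that $\nabla Q_t=0$ and $Q_{tt}=0$, so $Q$ is locally affine in $(x,t)$.

Take $z$ with $\Xi(z)<0$, and a ball $B\subset B_1$ centred at $z$ in which $\Xi<0$. The set $\{x\in B,\ \Xi(x)<t<0\}$ is connected. On it $Q$ is affine and positive, and $Q$ vanishes on and below the graph of $\Xi$. Hence, for some $\xi\ne0$ and $\ell=\xi\cdot(x-z)+|\xi|^2(t-\Xi(z))$,
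$$Q=\ell_+\ \text{ in }B\times(-2,0),\qquad\ell(x,\Xi(x))=0\ \text{ in }B.$$
So $(Q,\Xi)$ is flat in a small cylinder, and the same is true of $(P_j,\Theta_j)$ for some large $j$. Scaling back proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tdim}]
Assume that the compact set $E=\Sigma\cap K$ is not empty. By Theorem \ref{Tlip} and \eqref{taup}, there are $j_0\ge0$ and $c'>0$, depending on $K$ and on the solution, such that $\overline B_{2^{-j}}(x)\subset U$ and
$$c'4^{-j}\le\tau(x,2^{-j})\le T(x)/3\qquad\forall\,x\in K,\ \forall\,j\ge j_0.$$
We call an index $j\ge j_0$ good for $x$ if $\tau(x,2^{-j-1})\ge\tau(x,2^{-j})/16$. If $b$ indices in $[j_0,n)$ are not good, then the monotonicity of $\tau(x,\cdot)$ gives $c'4^{-n}\le16^{-b}\max_KT$. So $b\le n/2+O(1)$. Hence, for $n$ large independently of $x\in K$, at least $n/3$ indices in $[j_0,n)$ are good for $x$.

If $j$ is good for $x$, the rescaling \eqref{scal} with centre $(x,T(x))$ and parameters $2^{-j}$, $\tau(x,2^{-j})$ is normalized. By Proposition \ref{Phole}, $B_{2^{-j}}(x)$ contains a ball of radius $\eta2^{-j}$ disjoint from $E$. Thus $E$ is mean porous. That such sets have dimension less than $N$ is due to Koskela and Rohde \cite{KR}. We give the argument in the form needed here.

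Let $\mathcal W$ be the family of Whitney cubes of $\RR^N\setminus E$ with diameter at most $1$. Their union $W$ is bounded. Let $x\in E$, let $j$ be good for $x$, and let $J$ be a Whitney cube containing the centre of the ball just found. Its diameter lies between $\eta2^{-j}/5$ and $2^{-j}$. Hence the concentric cube $\lambda J$ contains $B_{2^{-j}}(x)$ for some $\lambda=\lambda(N,\eta)$, and a given cube arises from at most $1+\log_2(5/\eta)$ indices. Therefore, for large $n$,
\begin{equation}\label{big}
\Phi:=\sum_{J\in\mathcal W}1_{\lambda J}\ge c\,n\qquad\text{in }E+B_{2^{-n}}.
\end{equation}

Let $\mathcal M$ be the uncentred maximal operator on cubes. For $q\ge1$ with conjugate exponent $q'$, its norm on $L^{q'}$ is at most $Cq$. For $\psi\ge0$ we then have
$$\int\Phi\psi\,dx\le\lambda^N\sum_{J\in\mathcal W}\int_J\mathcal M\psi\,dx\le Cq\,|W|^{1/q}\|\psi\|_{L^{q'}}.$$
So $\int\Phi^q\,dx\le(Cq)^q|W|$. Summing the exponential series, $e^{\gamma\Phi}-1$ is integrable for some $\gamma=\gamma(N,m)>0$. By \eqref{big}, $|E+B_{2^{-n}}|=O(2^{-\ep_0n})$ with $\ep_0=\ep_0(N,m)\in(0,1]$. This is the bound on the Minkowski dimension. The last assertion follows because $x\mapsto(x,T(x))$ is locally Lipschitz.
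\end{proof}

\begin{proof}[Proof of Theorem \ref{Tall}]
Fix $t_0>0$. By \eqref{den2}, $\HH^{N-1}$-almost every $x_0\in\Gamma_{t_0}$ satisfies
\begin{equation}\label{good}
\mu_{t_0}(B_r(x_0))=O(r^{N-1}),\qquad\int_{B_r(x_0)\cap\Om_{t_0}}|\Delta p(x,t_0)|\,dx=o(r^{N-1}).
\end{equation}
At such a point consider the pressures $p_r(x,t)=r^{-1}p(x_0+rx,t_0+rt)$. Their arrival times $T_r$ vanish at the origin, and by Theorem \ref{Tlip} they are uniformly Lipschitz on bounded sets as $r\to0$.

By \eqref{jen}, \eqref{good} and the boundedness of $p(\cdot,t_0)$, there is $L$ such that $p_r(x,0)\le L|x|$ in $\RR^N$. By Remark \ref{Rpos}, this bounds $p_r$ locally uniformly for $t\le0$. For $t\ge0$ and any $\sigma>0$, we compare $p_r$ with the solution $\alpha(t)|x|^2+\beta(t)$ of \eqref{pre} defined by
$$\alpha'=4\alpha^2/\theta,\qquad\beta'=2aN\alpha\beta,\qquad\alpha(0)=\sigma,\quad\beta(0)=L^2/\sigma,$$
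which exists for $t<\theta/(4\sigma)$. Thus the $p_r$ are locally uniformly bounded in $\RR^{N+1}$. We apply Proposition \ref{Pcomp} on larger and larger cylinders. Every sequence $r\to0$ then has a subsequence along which $(p_r,T_r)\to(P,\Theta)$ locally uniformly, with $\{P>0\}=\{t>\Theta(x)\}$.

The function $w=\Delta P$ is nonnegative by \eqref{AB}, and by \eqref{good} it vanishes in $\{P>0\}\cap\{t=0\}$. The strong maximum principle for \eqref{eqw}, used along vertical segments, gives $w=0$ in $\{\Theta(x)<t\le0\}$. As in the proof of Proposition \ref{Phole}, for each component $O$ of $\{\Theta<0\}$ there are $\xi$ and $b$ such that
$$P=(\xi\cdot x+|\xi|^2t+b)_+\qquad\text{in }O\times(-\infty,0].$$
The function $\xi\cdot x+b$ is positive in $O$ and vanishes on $\partial O$, which is not empty since $0\notin O$. Hence $\xi\ne0$ and $O$ is the half-space $\{\xi\cdot x+b>0\}$. So there are at most two components, and by \eqref{nond} the origin lies on the boundary of at least one of them.

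If for every such limit the origin lies on the boundary of two components, then $x_0$ is a collision point. Otherwise, for some limit, it lies on the boundary of exactly one. For $t\le0$ this limit $P$ is a plane wave, or the sum of two plane waves whose supports are a positive distance apart at $t=0$. By uniqueness \cite{DK}, the same formula holds for small $t>0$. Hence $(P,\Theta)$ is flat in a small cylinder centred at the origin, and so is $(p_r,T_r)$ for some $r$. By Remark \ref{Rflat}, $x_0$ is regular.
\end{proof}

\section{Some examples}\label{S3}

The following examples show in which respects the results cannot be improved.

\medskip\noindent
{\bf First example.} For the Barenblatt pressure
$$p(x,t)=\frac\theta{4(t+1)}\Big((t+1)^\theta-|x|^2\Big)_+$$
we have $S=\overline B_1$ and $T(x)=|x|^{2/\theta}-1$ in $U$. The product $R\,|\nabla\log T|$ tends to $1$ as $|x|\to1$ and to $2/\theta$ as $|x|\to\infty$. So \eqref{main} has the right order both near $S$ and at infinity.

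\medskip\noindent
{\bf Second example.} Take as datum the sum of two copies of the previous one, centred at $\pm2e_1$. They evolve independently until their supports touch at the origin, and
$$T(se_1)=(2-|s|)^{2/\theta}-1\qquad\text{for }|s|<1.$$
Thus, for every $N$ and $m$, the function $T$ need not be differentiable, and the Lipschitz regularity in Theorem \ref{Tlip} is optimal.

\medskip\noindent
{\bf Third example.} Let $u_0$ be the characteristic function of $B_1\cup(B_3\setminus B_2)$. In the annulus $\{1<|x|<2\}$ the function $T$ is radial and positive. It tends to zero at the boundary, by comparison with small Barenblatt solutions supported initially in balls tangent to the annulus. So $T$ attains its maximum on a sphere, which is contained in $\Sigma$. Hence $\Sigma$ can have dimension at least $N-1$. Since this sphere lies in a single $\Gamma_t$, collision points cannot be omitted from Theorem \ref{Tall}.

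\medskip\noindent
{\bf Fourth example.} Let $O$ be any nonempty bounded open set, and $p(x,0)=\dist(x,\RR^N\setminus O)^2$. Comparison with the solutions $|x-y|^2/(1-4t/\theta)$, $y\notin O$, shows that $\Om_t=O$ for $t<\theta/4$. During that time $\partial\Om_t$ may be fractal, or even have positive Lebesgue measure. The restriction of our results to the complement of the initial support is therefore necessary.

\end{document}
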